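\documentclass[oneside]{amsart}
\usepackage{amssymb}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\renewcommand*{\div}{\operatorname{div}}
\newcommand*{\curl}{\operatorname{curl}}
\newcommand*{\loc}{\mathrm{loc}}
\newcommand*{\R}{\mathbb{R}}
\newcommand*{\eps}{\varepsilon}
\newcommand*{\one}{\mathbf{1}}
\newcommand*{\norm}[1]{\Vert #1\Vert}

\begin{document}

\title[Axisymmetric viscous plasmas at any speed of light]{Axisymmetric Viscous Plasmas at Any Speed of Light: Leray Solutions and Critical Well-Posedness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the three-dimensional incompressible Navier--Stokes--Maxwell system has a global weak solution for every axisymmetric initial datum of finite energy and every value of the speed of light $c$. No smallness or additional regularity is required, and swirl is allowed. The proof shows that the magnetic field can lose compactness only along a family of light rays of small capacity, and that such a family exerts a negligible force on a viscous fluid.

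When the velocity has no swirl and the magnetic field has pure swirl, we also show that the solution is unique and uniformly bounded for large $c$, assuming only that the data lie in the critical space $H^{1/2}$. These results extend a theorem of Ars\'enio, Hassainia and Houamed, which concerns large $c$ and smoother, well-prepared data.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

We study the Navier--Stokes--Maxwell system
\begin{equation}\label{NSM}
\begin{cases}
\begin{aligned}
&\partial_t u+u\cdot\nabla u=\nu\Delta u-\nabla p+j\times B, &\div u&=0,\\
&\tfrac1c\partial_tE-\curl B=-j, &\div E&=0,\\
&\tfrac1c\partial_tB+\curl E=0, &\div B&=0,\\
&j=\sigma\big(cE+P(u\times B)\big),
\end{aligned}
\end{cases}
\end{equation}
on $\R^+\times\R^3$, with divergence-free data $(u_0,E_0,B_0)$. The unknowns are the velocity $u$, the electromagnetic field $(E,B)$ and the current $j$. The viscosity $\nu$, the conductivity $\sigma$ and the speed of light $c$ are positive constants, and $P$ is Leray's projector.

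By a \emph{weak solution} we mean a distributional solution such that $(u,E,B)$ is weakly continuous from $[0,\infty)$ to $L^2$, attains the data, and satisfies
\begin{equation}\label{energy}
\norm{(u,E,B)(t)}_{L^2}^2+2\int_0^t\Big(\nu\norm{\nabla u}_{L^2}^2+\frac1\sigma\norm{j}_{L^2}^2\Big)ds\le\norm{(u_0,E_0,B_0)}_{L^2}^2
\end{equation}
for all $t\ge0$. The formal limit of \eqref{NSM} as $c\to\infty$ is
\begin{equation}\label{MHD}\tag{MHD}
\begin{cases}
\partial_tv+v\cdot\nabla v=\nu\Delta v-\nabla p+(\curl b)\times b, &\div v=0,\\
\partial_tb=\sigma^{-1}\Delta b+\curl(v\times b), &\div b=0.
\end{cases}
\end{equation}

Leray's construction of weak solutions applies to \eqref{MHD}, but it breaks down for \eqref{NSM}. Indeed, \eqref{energy} gives no compactness on $j$ or $B$, so the weak limit of the Lorentz force $j\times B$ cannot be identified directly.

In two dimensions, Masmoudi \cite{M} avoided this difficulty by propagating $H^s$ regularity of $(E,B)$, with $s>0$. Ars\'enio and Gallagher \cite{AG} made his bounds uniform in $c$. Recent preprints reach the energy space in two dimensions (Miao and Zheng \cite{MZ}) and in one dimension (Yu \cite{Y1}).

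In three dimensions, global solutions are known for small data in critical spaces \cite{IK,GIM,HIS}. Weak solutions with a large velocity are constructed in \cite{AG}, provided the electromagnetic field is small in $\dot H^s$ for some $s\in[\frac12,\frac32)$. The work closest to ours is the large-data theorem of Ars\'enio, Hassainia and Houamed \cite{AHH}, which we recall next.

\subsection{The axisymmetric structure}
Let $R_\alpha$ be the rotation of angle $\alpha$ about the vertical axis, and let $(e_r,e_\theta,e_z)$ be the cylindrical frame. A vector field $F$ is \emph{axisymmetric} if $F\circ R_\alpha=R_\alpha F$ for all $\alpha$. Such a field has \emph{no swirl} if $F\cdot e_\theta=0$, and \emph{pure swirl} if it is parallel to $e_\theta$.

Theorem 1.1 of \cite{AHH} considers families of axisymmetric data such that $u_0,E_0$ have no swirl, $B_0$ has pure swirl, and the bounds
\begin{equation}\label{AHHhyp}
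\begin{gathered}
(u_0,E_0,B_0)\in H^1\times H^{\frac32}\times H^{\frac32},\qquad c^{-1}(E_0,B_0)\in\dot B^{\frac52}_{2,1},\\
r^{-1}\curl u_0\in L^2,\qquad cE_0+P(u_0\times B_0)\in H^{\frac12}
\end{gathered}
\end{equation}
hold uniformly in $c$. It provides a unique global solution, with uniform bounds, once $c$ exceeds a threshold depending on the data. For a fixed value of $c$, this is a restriction on the size of the data.

\subsection{Aims and main results}
Our first theorem removes the threshold, all of \eqref{AHHhyp}, and the conditions on the swirl from the existence statement. To our knowledge, it is the first global existence result for \eqref{NSM} in three dimensions that covers arbitrarily large fields at a given speed of light.

\begin{thm}[Global weak solutions]\label{thm1}
Let $\nu,\sigma,c>0$ be arbitrary. For any divergence-free axisymmetric data $(u_0,E_0,B_0)\in L^2(\R^3)$, system \eqref{NSM} has a global axisymmetric weak solution. If $u_0,E_0$ have no swirl and $B_0$ has pure swirl, then this solution keeps that structure.
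\end{thm}

The proof occupies Sections \ref{sec2} to \ref{sec4}.

\begin{rem}
Theorem \ref{thm1} also holds for the Ohm law $j=\sigma(cE+u\times B)$, with no constraint on $\div E$. The only change in the proof is that Section \ref{sec3} is applied to $(PE,B,Pj)$.
\end{rem}

Our second theorem concerns uniqueness for large $c$. It replaces \eqref{AHHhyp} by the Sobolev regularity which is critical for \eqref{MHD}. We write $f^N=\one_{\{|D|\le N\}}f$.

\begin{thm}[Global well-posedness at critical regularity]\label{thm2}
Fix $\nu,\sigma>0$. Let $\mathcal D$ be a bounded subset of $H^{\frac12}(\R^3)$ made of divergence-free triples $(u_0,E_0,B_0)$, where $u_0$ is axisymmetric with no swirl and $B_0$ is axisymmetric with pure swirl. Assume that
\begin{equation}\label{tight}
\eps_N:=\sup_{f\in\mathcal D}\norm{f-f^N}_{\dot H^{\frac12}}\longrightarrow0\qquad\text{as }N\to\infty.
\end{equation}
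Then there are $c_0,C_0>0$ such that, for every $c>c_0$ and every datum in $\mathcal D$, system \eqref{NSM} has exactly one weak solution. It satisfies \eqref{energy} with equality, and
\begin{equation}\label{uniform}
\norm{(u,E,B)}_{L^\infty(\R^+;H^{\frac12})}+\norm{u}_{L^2(\R^+;\dot H^{\frac32}\cap L^\infty)}+\norm{(j,cE)}_{L^2(\R^+;\dot H^{\frac12})}\le C_0.
\end{equation}
If $\mathcal D$ is bounded in $H^s$ for some $s\in(\frac12,\frac32)$, then $(u,E,B)\in L^\infty(\R^+;H^s)$ and $(\nabla u,j)\in L^2(\R^+;H^s)$, uniformly in $c>c_0$.

Finally, as $c\to\infty$, the pair $(u,B)$ converges in $L^\infty(\R^+;\dot H^{\frac12})$ to the solution of \eqref{MHD} with data $(u_0,B_0)$, uniformly over $\mathcal D$.
\end{thm}

The proof is given in Section \ref{sec5}.

\begin{rem}
Condition \eqref{tight} holds for a single datum in $H^{\frac12}$. It also holds for any bounded subset of $H^s$ with $s>\frac12$, and thus under \eqref{AHHhyp}. The electric field need not be symmetric, nor of size $O(c^{-1})$ as \eqref{AHHhyp} requires. We do not reprove the higher-order bounds of \cite{AHH}. By uniqueness, they apply to our solution whenever the hypotheses of \cite{AHH} are met.
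\end{rem}

\begin{rem}
The strongest statement one could hope for is uniqueness and persistence of regularity for \emph{every} $c>0$, when $u,E$ have no swirl and $B$ has pure swirl. We neither prove nor disprove it. Our method gives no control on waves travelling along the axis, and only shows that they do not obstruct existence. Existence without symmetry is also left open.
\end{rem}

\subsection{Challenges and ingredients of proof}
Take $c=\sigma=1$. A high-frequency wave following a light ray $\gamma$ can be amplified by a factor as large as $\exp(\int_\gamma|u|\,dt)$, which \eqref{energy} does not control. This is a real obstruction. Yu \cite{Y2} constructs prescribed planar velocities tending to zero in $L^2_tH^1$, and electromagnetic data tending to zero in $L^2$, for which the currents stay bounded and $j\times B$ converges to a nonzero measure on a ray. We therefore do not try to prove that $B$ is compact. The argument has three steps.
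\begin{enumerate}
\item We split $(E,B)$ into wave packets and show that, away from the axis, each packet grows only through the velocity on its own ray. While a packet is within distance $\tau$ of the axis, we use only that $j\in L^2_{t,x}$, which costs $O(\tau^{1/2})$. Hence the high-frequency packets with $\int_\gamma|u|\,dt<K$, the integral being taken outside that region, have total size $O(e^K\tau^{1/2})$.
\item The remaining rays form a set of logarithmic capacity $O(K^{-2}\log\frac1\tau)$ in the meridian plane. For $K=(\log\frac1\tau)^{2/3}$, both quantities vanish as $\tau\to0$.
\item We modify the test functions so that they nearly vanish on these rays and remain divergence free. The momentum equation shows that the modification is harmless.
\end{enumerate}

Several ideas are borrowed. Passing to the limit despite concentration on a small set is the concentration-cancellation principle of DiPerna and Majda \cite{DM}. Test functions adapted to obstacles of small capacity come from homogenization \cite{CM,A}. We also use wave packets \cite{CF} and equilibrium measures \cite{La}.

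Theorem \ref{thm2} is obtained by perturbing a global solution of \eqref{MHD}, in the spirit of \cite{GIP}. We use the functional framework of \cite{AG} and estimates for \eqref{MHD} that go back to Lei \cite{Le}.

\subsection{Notation}
We write $A\lesssim B$ for $A\le CB$, and indicate additional dependencies of $C$ by a subscript. A norm $\norm\cdot$ without subscript is that of $L^2(\R^3)$. For $x=(x_h,x_3)$, we set $r(x)=|x_h|$ and $\bar x=(r(x),x_3)\in\R^2$. The map $x\mapsto\bar x$ is $1$-Lipschitz.

We fix a smooth radial probability density $\varphi$ supported in the unit ball. Then $J_\eps$ is the convolution with $\eps^{-3}\varphi(\cdot/\eps)$, and $J_0=\mathrm{Id}$. For Besov spaces and dyadic blocks $\Delta_k$, we follow \cite{BCD}.

\section{The axisymmetric structure, potentials and dispersion}\label{sec2}

Away from the axis, axisymmetric functions obey two-dimensional estimates. The two versions of this principle that we need rest on the identity
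\begin{equation}\label{rings}
|x-R_\alpha x'|^2=|\bar x-\bar x'|^2+2r(x)r(x')\big(1-\cos(\alpha-\alpha_0)\big),
\end{equation}
where $\alpha_0$ depends on $x$ and $x'$. For $g\ge0$ and $\eps>0$, define
\[
\mathcal U_\eps g(x)=\int_{\R^3}\frac{g(x')}{(|x-x'|+\eps)^2}\,dx'.
\]
For $w\in H^1(\R^3)$, $\delta\ge0$ and $0<\eps<\rho$, we have
\begin{equation}\label{pointwise}
\begin{gathered}
|J_\eps J_\delta w|\lesssim\mathcal U_{\eps+\delta}|\nabla w|,\qquad
|\nabla J_\eps w|\lesssim\eps^{-1}\mathcal U_\eps|\nabla w|,\\
|J_\eps w-J_\rho w|(x)\lesssim\mathcal U_\eps\big(\one_{\{|\cdot-x|\le\rho\}}|\nabla w|\big)(x).
\end{gathered}
\end{equation}
The first bound follows by mollifying $|w|\lesssim|\cdot|^{-2}*|\nabla w|$, and the second is immediate. The third follows by integrating $|\partial_sJ_sw(x)|\lesssim s^{-3}\int_{|x'-x|\le s}|\nabla w|$ over $s\in[\eps,\rho]$.

\begin{lem}\label{lem:pot}
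Let $g\in L^2(\R^3)$ be nonnegative and invariant under all $R_\alpha$. For finitely many points $x_i$ off the axis, and numbers $\eps_i>0$, $\mu_i\ge0$,
\[
\Big(\sum_i\mu_i\,\mathcal U_{\eps_i}g(x_i)\Big)^2\lesssim\norm g^2\sum_{i,l}\frac{\mu_i\mu_l}{r(x_i)}\log\Big(2+\frac{r(x_i)}{|\bar x_i-\bar x_l|+\eps_i+\eps_l}\Big).
\]
In particular, if $r(x)\ge\tau>0$ and $\eps\le\frac12$, then
\begin{equation}\label{onepoint}
\mathcal U_\eps g(x)\lesssim_\tau|\log\eps|^{\frac12}\norm g.
\end{equation}
\end{lem}

\begin{proof}
By invariance, $\mathcal U_{\eps_i}g(x_i)=\langle g,k_i\rangle$, where $k_i$ is the average over $\alpha$ of $(|\cdot-R_\alpha x_i|+\eps_i)^{-2}$. By the Cauchy--Schwarz inequality, it suffices to estimate $\langle k_i,k_l\rangle$. The elementary bound
\[
\int_{\R^3}\frac{dx}{(|x|+\eps)^2(|x-x'|+\eps')^2}\lesssim\frac1{|x'|+\eps+\eps'}
\]
gives
\[
\langle k_i,k_l\rangle\lesssim\int_{|\alpha-\alpha_0|\le\pi}\frac{d\alpha}{|x_i-R_\alpha x_l|+\eps_i+\eps_l}.
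\]
On this range, $|x_i-R_\alpha x_l|\gtrsim|\bar x_i-\bar x_l|+r(x_i)|\alpha-\alpha_0|$. This follows from \eqref{rings}, upon noting that $|\bar x_i-\bar x_l|\ge r(x_i)/2$ when $r(x_l)\le r(x_i)/2$. Integrating in $\alpha$ concludes the proof.
\end{proof}

Fix a radial $q\in C_c^\infty(\R^3\setminus\{0\};[0,1])$ equal to $1$ on $\{\frac12\le|\xi|\le2\}$, and set $Q_\lambda=q(D/\lambda)$.

\begin{lem}\label{lem:disp}
Let $g\in L^2(0,T;L^1(\R^3))$ be vector valued and supported in $\{r\ge\tau\}$. Assume that $|g|$ is invariant under all $R_\alpha$. Then
\[
\sup_{t\le T}\Big\|\int_0^te^{\pm is|D|}Q_\lambda g(s)\,ds\Big\|\lesssim_{T,\tau}\lambda^{\frac34}\norm g_{L^2_tL^1}.
\]
\end{lem}

\begin{proof}
The kernel of $e^{it|D|}Q_\lambda^2$ is
\[
k_t(x)=\frac1{2\pi^2|x|}\int_0^\infty e^{it\varrho}q(\varrho/\lambda)^2\varrho\sin(\varrho|x|)\,d\varrho.
\]
Integration by parts gives $|k_t(x)|\lesssim\lambda^3(1+\lambda|x|)^{-1}\big(1+\lambda\big||x|-|t|\big|\big)^{-2}$.

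Let $r(x),r(x')\ge\tau$ and let $m\ge0$ be an integer. By \eqref{rings}, the condition $m\le\lambda|x-R_\alpha x'|\le m+1$ confines $\cos(\alpha-\alpha_0)$ to an interval of length at most $(m+1)/(\lambda\tau)^2$. It therefore confines $\alpha$ to a set of measure $O(\sqrt{m+1}/(\lambda\tau))$. Hence
\[
\int_0^{2\pi}|k_t(x-R_\alpha x')|\,d\alpha\lesssim\frac{\lambda^2}\tau\sum_{m\ge0}\frac{(m+1)^{-\frac12}}{(1+|m-\lambda|t||)^2}\lesssim\frac{\lambda^{\frac32}}{\tau|t|^{\frac12}}.
\]
We now expand the square of the norm in the statement and average over rotations, using the invariance of $|g|$. This bounds it by
\[
C\lambda^{\frac32}\tau^{-1}\int_0^T\!\!\int_0^T|s-s'|^{-\frac12}\norm{g(s)}_{L^1}\norm{g(s')}_{L^1}\,ds\,ds',
\]
and Young's inequality finishes the proof.
\end{proof}

\section{A priori estimates}\label{sec3}

Use $(\sigma c^2t,\sigma cx)$ as variables, and $(u,E,B)/c$ and $j/(\sigma c^2)$ as unknowns. This reduces \eqref{NSM} to the case $c=\sigma=1$, with viscosity $\nu\sigma$. We adopt this normalization in Sections \ref{sec3} and \ref{sec4}.

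Fix $T,R,M\ge1$ and $r_0\in(0,1)$, and set $\mathcal K=\{|x|\le R,\ r(x)\ge r_0\}$. In this section, implicit constants may depend on $T,R,M,r_0$, and time norms are taken over $[0,T]$.

Let $u$ be axisymmetric, let $\delta>0$, and put $v=J_\delta u$. Let $U=(E,B)\in C([0,T];L^2)$ be an axisymmetric divergence-free solution of
\begin{equation}\label{MO}
\partial_tE-\curl B=-j,\qquad\partial_tB+\curl E=0,\qquad j=E+P(v\times B),
\end{equation}
with $U(0)=U_0$. We assume that
\begin{equation}\label{M}
\norm{(u,U)}_{L^\infty_tL^2}+\norm{(\nabla u,j)}_{L^2_tL^2}+\norm{\partial_tu}_{L^2_tH^{-2}}\le M.
\end{equation}
Choose a smooth real radial $\chi_0$, supported in $\{\frac12\le|\xi|\le2\}$, such that $\sum_{\lambda\in2^{\mathbb Z}}\chi_0(\xi/\lambda)^2=1$ for $\xi\ne0$. For dyadic $\Lambda$, set $S_\Lambda=\mathrm{Id}-\sum_{\lambda\ge\Lambda}\chi_0(D/\lambda)^2$.

The following proposition says that the high frequencies of $B$ are uniformly small outside a moving set of small capacity.

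\begin{prop}\label{prop:main}
Let $\kappa\in(0,1)$. There are $\delta_0,\Lambda_0>0$, depending only on $\kappa,T,R,M,r_0$ and $U_0$, with the following property. If $\delta\le\delta_0$ and $\Lambda\ge\Lambda_0$, then there is a function $\psi:[0,T]\times\R^2\to[0,1]$ such that
\begin{equation}\label{psi}
\norm\psi_{L^\infty_tL^4(\R^2)}+\norm{\Delta\psi}_{L^\infty_tL^1(\R^2)}+\norm{\partial_t\psi}_{L^\infty_tL^{3/2}(\R^2)}\le\kappa
\end{equation}
and, for all $t\in[0,T]$,
\begin{equation}\label{good}
\norm{(\mathrm{Id}-S_\Lambda)B(t)}_{L^2(\mathcal K_t)}\le\kappa,
\end{equation}
where
\[
\mathcal K_t=\big\{x\in\mathcal K:\ \psi(t,y)<1\text{ for some $y$ with }|y-\bar x|\le\delta\big\}.
\]
The function $\psi(t,y)$ is Lipschitz in $t$ and smooth in $y$. It is supported in a disk that depends only on $R$ and $T$.
\end{prop}

\subsection{Wave packets}
The symmetric matrix $\mathcal M(\xi)(E,B)=(-\xi\times B,\xi\times E)$ has eigenvalues $0$ and $\pm|\xi|$. Let $\Pi_\pm(\xi)$ be the orthogonal projectors associated with $\pm|\xi|$. They are smooth away from $0$ and homogeneous of degree zero. As Fourier multipliers, they annihilate pairs of gradients, and $U=\Pi_+U+\Pi_-U$. With $L_\pm=\partial_t\pm i|D|$, system \eqref{MO} gives
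\begin{equation}\label{half}
L_\pm\Pi_\pm U=-\Pi_\pm(j,0)=-\Pi_\pm\mathcal N[v]U,\qquad\text{where }\ \mathcal N[w]U=(E+w\times B,0).
\end{equation}

To each dyadic frequency $\lambda\ge2$ we attach two lengths,
\[
\rho=\lambda^{-\frac1{1000}}\qquad\text{and}\qquad\eps=\lambda^{-\frac78}=\rho^{875}.
\]
We split $\chi_0(\xi/\lambda)^2=\sum_\omega\chi_{\lambda,\omega}(\xi)^2$, where $\omega$ runs over $O(\rho^{-6})$ unit vectors. Each $\chi=\chi_{\lambda,\omega}$ is real, is supported where $|\xi/|\xi|-\omega|\le\rho^3$, and satisfies $|\partial^\alpha\chi|\lesssim_\alpha(\lambda\rho^3)^{-|\alpha|}$.

Let $Y$ be any of the operators $\chi(D)$, $\chi(D)\Pi_\pm$, $Q_\lambda\Pi_\pm$. Its kernel $k$ satisfies $|k(x)|\lesssim_N\lambda^3(1+\lambda\rho^3|x|)^{-N}$ for all $N$. Consequently, for any Lipschitz function $a$,
\begin{equation}\label{kernel}
\norm{[Y,a]}_{L^2\to L^2}\lesssim\lambda^{-1}\rho^{-12}\norm{\nabla a}_{L^\infty},\qquad\norm{k\one_{\{|x|\ge\rho\}}}_{L^1\cap L^2}\lesssim\lambda^{-1}.
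\end{equation}

Fix a smooth real $\phi$, supported in the unit ball, with $\sum_{m\in\mathbb Z^3}\phi(\cdot-m)^2=1$. For each $\omega$, fix a rotation $O_\omega$ mapping $e_z$ to $\omega$. A \emph{packet} is a quadruple $\gamma=(\lambda,\omega,\pm,x_0)$ with $x_0\in\rho O_\omega\mathbb Z^3$. We associate with it the ray $\gamma(t)=x_0\pm t\omega$ and
\[
\phi_\gamma=\phi\Big(O_\omega^{-1}\frac{x-\gamma(t)}\rho\Big),\qquad A_\gamma=\phi_\gamma\,\chi(D)\Pi_\pm,\qquad f_\gamma=A_\gamma U,\qquad m_\gamma=\norm{f_\gamma}_{L^\infty_tL^2}.
\]
We write $\rho_\gamma,\eps_\gamma$ when several frequencies are present. At each time, with sums over packets of frequency $\lambda\ge\Lambda$,
\begin{equation}\label{frame}
\begin{gathered}
\sum A_\gamma^*f_\gamma=(\mathrm{Id}-S_\Lambda)U,\qquad\sum\norm{A_\gamma g}^2\le\norm{\one_{\{|D|\ge\Lambda/2\}}g}^2,\\
\Big\|\sum A_\gamma^*g_\gamma\Big\|^2\le\sum\norm{g_\gamma}^2.
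\end{gathered}
\end{equation}

The operators $A_\gamma$ almost commute with the flow. For $\xi$ in the support of $\chi$ and any $\xi'\in\R^3$, we have
\[
\big||\xi+\xi'|-|\xi|-\omega\cdot\xi'\big|\lesssim\rho^3|\xi'|+\lambda^{-1}|\xi'|^2.
\]
Moreover, $\partial_t\phi_\gamma=\mp\omega\cdot\nabla\phi_\gamma$ and $\norm{|\xi'|^l\widehat\phi_\gamma}_{L^1}\lesssim\rho^{-l}$ for $l=1,2$. Young's inequality on the Fourier side thus shows that $\mathcal C_\gamma=L_\pm A_\gamma-A_\gamma L_\pm$ satisfies
\begin{equation}\label{transport}
\norm{\mathcal C_\gamma g}\lesssim\rho^2\norm{\chi(D)g}.
\end{equation}
By \eqref{half},
\begin{equation}\label{packet}
L_\pm f_\gamma=-A_\gamma(j,0)+\mathcal C_\gamma U.
\end{equation}

Let $\mathcal P_\lambda$ be the set of packets of frequency $\lambda$ with $|x_0|\le R+3T+4$. It contains $O(\rho^{-3})$ packets for each $\omega$, hence $O(\rho^{-9})$ in total. From \eqref{transport}, and then from \eqref{packet} and \eqref{frame}, we obtain
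\begin{equation}\label{trivial}
\sum_{\gamma\in\mathcal P_\lambda}\norm{\mathcal C_\gamma U}_{L^1_tL^2}^2\lesssim\rho,\qquad\sum_{\gamma\in\mathcal P_\lambda}m_\gamma^2\lesssim1.
\end{equation}

We now introduce a parameter $\tau\in(0,r_0/4)$. From here on we assume that $\delta\le\tau^2/3$, and we consider only frequencies for which $\rho\le\tau^2/3$.

A packet is \emph{visible} if $\operatorname{dist}(\gamma(t),\mathcal K)\le2\rho$ for some $t\in[0,T]$. In that case, $|\gamma(t)|\le R+T+2$ on $[0,T]$, and $r_\gamma(t):=r(\gamma(t))$ is at least $r_0/2$ at some time. If $r_\gamma$ also takes a value below $r_0/4$, then $|\omega_h|\ge r_0/(4T)$. It follows that, for all $s>0$,
\begin{equation}\label{crossing}
\big|\{t\in[0,T]:r_\gamma(t)\le s\}\big|\lesssim s.
\end{equation}
For a visible packet, we define the interval $I_\gamma=\{t\in[0,T]:r_\gamma(t)<\tau\}$ and the amplification exponent
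\[
h_\gamma=\int_{[0,T]\setminus I_\gamma}\ \sup_{|x-\gamma(t)|\le\rho}|J_\eps v(t,x)|\,dt.
\]

\subsection{Controlling the electromagnetic field along a ray}

\begin{lem}\label{lem:growth}
Every visible packet satisfies
\[
m_\gamma\lesssim e^{h_\gamma}\Big(\norm{f_\gamma(0)}+\tau^{\frac12}\norm{A_\gamma(j,0)}_{L^2_tL^2}+\mathcal R_\gamma\Big),
\]
with a constant independent of $\tau$. The remainders obey $\sum\mathcal R_\gamma^2\lesssim_\tau\rho^{\frac13}$, where the sum is over the visible packets of frequency $\lambda$.
\end{lem}

\begin{proof}
We treat the sign $+$, the other one being symmetric. Call a function \emph{negligible} if, on $[0,T]\setminus I_\gamma$, it equals $L_+a+a'$ with $a\in W^{1,1}_tH^1$ and
\[
\norm a_{L^\infty_tL^2}+\norm{a'}_{L^1_tL^2}\lesssim_\tau\lambda^{-\frac1{10}}.
\]
Let $\zeta(r)\in[0,1]$ be smooth, equal to $0$ for $r\le\tau/4$ and to $1$ for $r\ge\tau/2$. Set $\mathcal N_s=\zeta\mathcal N[J_sv]$ for $s\in\{\eps,\rho\}$, and $\widetilde\Pi=Q_\lambda\Pi_+$.

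\emph{Step 1: the axis and the finest scales of $v$.}
By \eqref{half},
\[
A_\gamma(j,0)=A_\gamma(1-\zeta)\mathcal N[v]U+A_\gamma g+A_\gamma\mathcal N_\eps U,\qquad g=\big(\zeta(v-J_\eps v)\times B,0\big).
\]
For $t\notin I_\gamma$, the supports of $\phi_\gamma$ and $1-\zeta$ are at distance at least $\rho$. Since $\mathcal N[v]U$ is bounded in $L^\infty_t(L^2+L^1)$, the first term is negligible by \eqref{kernel}.

Next, $|g|$ is invariant under rotations, and $\norm g_{L^2_tL^1}\lesssim\eps$ by \eqref{M}. By Lemma \ref{lem:disp}, the solution of $L_+G=Q_\lambda g$ with $G(0)=0$ satisfies $\norm G_{L^\infty_tL^2}\lesssim_\tau\lambda^{\frac34}\eps=\lambda^{-\frac18}$. Hence $A_\gamma g=L_+A_\gamma G-\mathcal C_\gamma G$ is negligible.

\emph{Step 2: commutation.}
We have
\[
A_\gamma\mathcal N_\eps U=\widetilde\Pi\mathcal N_\eps\phi_\gamma\chi(D)U+[\phi_\gamma,\widetilde\Pi]\mathcal N_\eps\chi(D)U+\phi_\gamma\widetilde\Pi[\chi(D),\mathcal N_\eps]U.
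\]
By \eqref{pointwise} and \eqref{onepoint},
\[
\norm{\mathcal N_\eps}_{L^2_tL^\infty}+\eps\norm{\nabla\mathcal N_\eps}_{L^2_tL^\infty}\lesssim_\tau(\log\lambda)^{\frac12}.
\]
By \eqref{kernel}, both commutator terms are therefore of size $\lambda^{-\frac18}\rho^{-12}(\log\lambda)^{\frac12}$ in $L^1_tL^2$, and are negligible.

Now write $\phi_\gamma\chi(D)U=f_\gamma+\phi_\gamma W$, where $W=\chi(D)\Pi_-U$ is the wave moving in the opposite direction. Up to negligible terms, we have found that
\begin{equation}\label{three}
A_\gamma(j,0)=\widetilde\Pi\mathcal N_\eps f_\gamma+\widetilde\Pi\mathcal N_\rho\phi_\gamma W+\widetilde\Pi(\mathcal N_\eps-\mathcal N_\rho)\phi_\gamma W.
\end{equation}

\emph{Step 3: reflection by the large scales.}
The second term in \eqref{three} oscillates in time. By \eqref{M}, the matrix $Z=\phi_\gamma\mathcal N_\rho$ satisfies
\[
\norm Z_{L^\infty_tH^3}+\norm{\partial_tZ}_{L^2_tL^\infty}\lesssim_\tau\rho^{-4}.
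\]
Also, $\norm{[|D|,Z]}_{L^2\to L^2}\lesssim\norm{|\xi|\widehat Z}_{L^1}\lesssim\norm Z_{H^3}$, and $L_-W$ is bounded in $L^2_tL^2$ by \eqref{half}. Thus
\[
\norm{ZW}_{L^\infty_tL^2}+\norm{L_-(ZW)}_{L^1_tL^2}\lesssim_\tau\rho^{-4}.
\]
Since $L_+-L_-=2i|D|$, we can write
\[
\widetilde\Pi ZW=L_+\frac{\widetilde\Pi}{2i|D|}ZW-\frac{\widetilde\Pi}{2i|D|}L_-(ZW).
\]
This is negligible, because $|D|^{-1}\widetilde\Pi$ has norm $O(\lambda^{-1})$.

\emph{Step 4: reflection by the intermediate scales.}
The last term in \eqref{three} is small because opposite packets meet only briefly. Its $L^1_tL^2$ norm is at most
\[
\beta_\gamma:=H_\gamma\norm{\phi_\gamma W}_{L^2_tL^2},\qquad\text{where }\ H_\gamma^2=\int_0^T\sup_{|x-\gamma(t)|\le\rho}\zeta^2|J_\eps v-J_\rho v|^2\,dt.
\]
Group the visible packets of frequency $\lambda$ and sign $+$ into \emph{columns}. Two packets are in the same column if they have the same $\omega$ and their rays lie on the same line.

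At each time, $\norm{\phi_\gamma W}^2=\sum_{\gamma'}\norm{\phi_\gamma f_{\gamma'}}^2$, where $\gamma'=(\lambda,\omega,-,x_0')$. A term of this sum vanishes unless $|x_0-x_0'+2t\omega|\le2\rho$. This condition holds for a time at most $2\rho$. It also forces $\gamma'$ to lie in $\mathcal P_\lambda$, on a line within distance $2\rho$ of that of $\gamma$. Each $\gamma'$ is related in this way to $O(1)$ columns, so \eqref{trivial} gives
\begin{equation}\label{col1}
\sum_{\text{columns }\mathfrak c}\ \sup_{\gamma\in\mathfrak c}\norm{\phi_\gamma W}_{L^2_tL^2}^2\lesssim\rho.
\end{equation}

On the other hand, we use the last bound in \eqref{pointwise} and apply \eqref{onepoint} to the invariant function $\one_{\{|\bar x-\bar\gamma(t)|\le2\rho\}}|\nabla v|$. This yields
\[
\sum_{\gamma\in\mathfrak c}H_\gamma^2\lesssim_\tau\log\lambda\int_0^T\!\!\int_{\R^3}|\nabla v|^2\ \#\{\gamma\in\mathfrak c:|\bar x-\bar\gamma(t)|\le2\rho\}\,dx\,dt.
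\]
At a given time, the centers of a column have the form $x_*+s\omega$, with $s\in\rho\mathbb Z$, and lie in a bounded region. For the packets being counted, both $x_{*,3}+s\omega_3$ and $|x_{*,h}+s\omega_h|^2$ belong to given intervals of length $O(\rho)$. Since $\omega_3^2\ge\frac12$ or $|\omega_h|^2\ge\frac12$, this confines $s$ to at most two intervals of length $O(\rho^{\frac12})$. The count is therefore $O(\rho^{-\frac12})$. Together with \eqref{col1}, this gives
\begin{equation}\label{col2}
\sum_\gamma\beta_\gamma^2\lesssim_\tau\rho^{\frac12}\log\lambda\lesssim\rho^{\frac13}.
\end{equation}

\emph{Step 5: conclusion.}
Outside $I_\gamma$, equation \eqref{packet} now reads
\[
L_+(f_\gamma-a)=-\widetilde\Pi\mathcal N_\eps f_\gamma+a',
\]
where
\[
\norm a_{L^\infty_tL^2}+\norm{a'}_{L^1_tL^2}\le\mathcal R_\gamma:=C_\tau\lambda^{-\frac1{10}}+\beta_\gamma+\norm{\mathcal C_\gamma U}_{L^1_tL^2}.
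\]
Because $f_\gamma(t)$ is supported in the ball of radius $\rho$ about $\gamma(t)$,
\[
\norm{\widetilde\Pi\mathcal N_\eps f_\gamma}\le\Big(1+\sup_{|x-\gamma(t)|\le\rho}|J_\eps v|\Big)\norm{f_\gamma}.
\]
We apply the $L^2$ estimate for $L_+$ and Gr\"onwall's lemma on each of the (at most two) components of $[0,T]\setminus I_\gamma$. On $I_\gamma$ we use \eqref{packet} directly, together with $|I_\gamma|\lesssim\tau$, which follows from \eqref{crossing}. This proves the bound on $m_\gamma$. The bound on $\sum\mathcal R_\gamma^2$ follows from \eqref{trivial}, \eqref{col2} and $\rho^{-9}\lambda^{-\frac15}\le\rho$.
\end{proof}

\subsection{Controlling the velocity field along rays}

We next show that the rays with a large exponent $h_\gamma$ have small capacity.

\begin{lem}\label{lem:cap}
Let $K>0$, and let $\mathcal W$ be a finite set of visible packets, of any frequencies, such that $h_\gamma\ge K$ on $\mathcal W$. Then there is a function $\psi$, with the range, regularity and support described in Proposition \ref{prop:main}, such that:
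\begin{enumerate}
\item $\psi(t,y)=1$ whenever $|y-\bar\gamma(t)|\le2\rho_\gamma+\delta$ for some $\gamma\in\mathcal W$;
\item the left-hand side of \eqref{psi} is $O(K^{-2}\log\frac1\tau)$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume that $\mathcal W$ is not empty. Set $R_*=6(R+T+3)$. For $\gamma,\gamma'\in\mathcal W$, define
\[
d(t)=|\bar\gamma(t)-\bar\gamma'(t)|,\qquad\varrho=\rho_\gamma+\rho_{\gamma'}+\delta,\qquad d_*=\varrho+\max_{[0,T]}d,\qquad\ell(\gamma,\gamma')=\log\frac{R_*}{d_*}.
\]
The kernel $\ell$ is symmetric and at least $1$. Note also that $\varrho\le\tau^2$.

\emph{Step 1: two rays cannot stay close for long.}
We claim that
\begin{equation}\label{tworays}
\int_{[0,T]\setminus I_\gamma}\frac1{r_\gamma}\log\Big(2+\frac{r_\gamma}{d+\varrho}\Big)dt\lesssim\ell(\gamma,\gamma')\log\frac1\tau.
\end{equation}
The first task is to find $t_1,t_2\in[0,T]$ such that, on $[0,T]$,
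\begin{equation}\label{logs}
\log\Big(2+\frac{r_\gamma}{d+\varrho}\Big)\lesssim\ell(\gamma,\gamma')+\sum_{i=1}^2\log\Big(2+\frac{r_\gamma}{|t-t_i|}\Big).
\end{equation}
This is clear if $\varrho\ge d_*/2$, so assume that $\max d\ge d_*/2$.

For any polynomial $Q$ of degree at most $n$, there are $t_1,\dots,t_n\in[0,T]$ such that, on $[0,T]$,
\[
|Q(t)|\ge\max_{[0,T]}|Q|\ \prod_{i=1}^n\frac{|t-t_i|}{2T}.
\]
To see this, factor $Q$ and project its roots onto $[0,T]$. We distinguish two cases.
\begin{itemize}
\item If $\max|\gamma_3-\gamma_3'|\ge d_*/4$, we take $Q=\gamma_3-\gamma'_3$. Then $d(t)\gtrsim d_*|t-t_1|$, and \eqref{logs} follows.
\item Otherwise $\max|r_\gamma-r_{\gamma'}|\ge d_*/4$, and the quadratic polynomial $Q=r_\gamma^2-r_{\gamma'}^2$ satisfies $\max|Q|\ge d_*^2/16$. At times when $d\ge r_\gamma$ there is nothing to prove. At other times $|Q|\le3r_\gamma d$, whence
\[
\frac{r_\gamma}d\lesssim\frac1{d_*^2}\cdot\frac{r_\gamma}{|t-t_1|}\cdot\frac{r_\gamma}{|t-t_2|}.
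\]
This gives \eqref{logs} again.
\end{itemize}

Now split $[0,T]\setminus I_\gamma$ into the $O(\log\frac1\tau)$ sets $\{s/2<r_\gamma\le s\}$, with $s$ dyadic. Each has measure $O(s)$ by \eqref{crossing}. The integral of $s^{-1}\log(2+s/|t-t_i|)$ over a set of measure $O(s)$ is $O(1)$. Hence each set contributes $O(\ell(\gamma,\gamma'))$ to the integral in \eqref{tworays}, and the claim is proved.

\emph{Step 2: a lower bound on the energy.}
For a probability vector $(\mu_\gamma)_{\gamma\in\mathcal W}$, set $\mathcal I(\mu)=\sum\mu_\gamma\mu_{\gamma'}\ell(\gamma,\gamma')$. We show that
\begin{equation}\label{lower}
K^2\lesssim\mathcal I(\mu)\log\frac1\tau.
\end{equation}
Fix $t$. For each $\gamma$ such that $t\notin I_\gamma$, pick a point $x_\gamma$ realizing the supremum in the definition of $h_\gamma$. Then $r(x_\gamma)$ is comparable to $r_\gamma(t)$, and
\[
\log\Big(2+\frac{r(x_\gamma)}{|\bar x_\gamma-\bar x_{\gamma'}|+\eps_\gamma+\eps_{\gamma'}+2\delta}\Big)\lesssim\log\Big(2+\frac{r_\gamma}{d+\varrho}\Big).
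\]
Indeed, if $d\ge2\varrho$, then $|\bar x_\gamma-\bar x_{\gamma'}|\ge(d+\varrho)/3$. If $d<2\varrho$, the left-hand side is $O(\log\frac1\varrho)$ because $\eps_\gamma+\eps_{\gamma'}+\delta\ge(\varrho/3)^{875}$. The right-hand side is then at least a multiple of $\log\frac1\varrho$, because $r_\gamma\ge\tau\ge\varrho^{\frac12}$.

By \eqref{pointwise}, $|J_{\eps_\gamma}v|\lesssim\mathcal U_{\eps_\gamma+\delta}|\nabla u|$. Lemma \ref{lem:pot} therefore gives
\[
K\le\sum_\gamma\mu_\gamma h_\gamma\lesssim\int_0^T\norm{\nabla u}\bigg(\sum_{\gamma,\gamma'}\mu_\gamma\mu_{\gamma'}\frac{\one_{t\notin I_\gamma}}{r_\gamma}\log\Big(2+\frac{r_\gamma}{d+\varrho}\Big)\bigg)^{\frac12}dt.
\]
Now \eqref{lower} follows from the Cauchy--Schwarz inequality, \eqref{M} and \eqref{tworays}.

\emph{Step 3: the equilibrium potential.}
Let $\mu$ minimize $\mathcal I$ among probability vectors. Differentiating in the direction of each vertex of the simplex, we find
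\begin{equation}\label{frostman}
\sum_{\gamma'}\ell(\gamma,\gamma')\mu_{\gamma'}\ge\mathcal I(\mu)\qquad\text{for all }\gamma\in\mathcal W.
\end{equation}
Let $\eta\in C_c^\infty(\R^2;[0,1])$ equal $1$ for $|y|\le R_*$ and vanish for $|y|\ge\frac32R_*$. Define
\[
V_\rho(y)=\eta(y)\log\frac{2R_*}{\sqrt{|y|^2+\rho^2}}\ge0,\qquad V(t,y)=\frac1{\mathcal I(\mu)}\sum_{\gamma'}\mu_{\gamma'}V_{\rho_{\gamma'}}\big(y-\bar\gamma'(t)\big).
\]
The quantity $\norm{V_\rho}_{L^4}+\norm{\Delta V_\rho}_{L^1}+\norm{\nabla V_\rho}_{L^{3/2}}$ is bounded uniformly in $\rho$, and the curves $\bar\gamma'$ are $1$-Lipschitz. By \eqref{lower}, the function $V$ thus satisfies the estimate (2).

If $|y-\bar\gamma(t)|\le2\rho_\gamma+\delta$, then $|y-\bar\gamma'(t)|+\rho_{\gamma'}\le2d_*\le R_*$. Hence $V_{\rho_{\gamma'}}(y-\bar\gamma'(t))\ge\ell(\gamma,\gamma')$, and $V(t,y)\ge1$ by \eqref{frostman}.

Finally, put $\psi=\beta(V)$, where $\beta$ is smooth and concave, with $\beta(0)=0$, $0\le\beta'\le2$ and $\beta=1$ on $[1,\infty)$. Property (1) holds, and $\psi\le2V$, $|\partial_t\psi|\le2|\partial_tV|$. Moreover,
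\[
\Delta\psi=\beta'(V)\Delta V+\beta''(V)|\nabla V|^2.
\]
The last term is nonpositive and $\int\Delta\psi\,dy=0$, so $\norm{\Delta\psi}_{L^1}\le4\norm{\Delta V}_{L^1}$. This proves (2).
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}
Take $K=(\log\frac1\tau)^{\frac23}$ and $\delta_0=\tau^2/3$. Given $\Lambda$, choose a dyadic $\Lambda'>\Lambda$ such that $\norm{(\mathrm{Id}-S_{\Lambda'})U}_{L^\infty_tL^2}\le\kappa/2$. This is possible because $U([0,T])$ is compact in $L^2$. The number $\Lambda'$ depends on the solution, but no estimate below depends on it.

Let $\mathcal W$ be the finite set of visible packets with $\Lambda\le\lambda<\Lambda'$ and $h_\gamma\ge K$. Let $\psi$ be given by Lemma \ref{lem:cap}. The left-hand side of \eqref{psi} is then $O((\log\frac1\tau)^{-\frac13})$.

We split the sum $(S_{\Lambda'}-S_\Lambda)U=\sum_{\Lambda\le\lambda<\Lambda'}A_\gamma^*f_\gamma$ into two parts. By \eqref{frame} and Lemma \ref{lem:growth}, the visible packets outside $\mathcal W$ contribute in $L^2$ at most
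\begin{equation}\label{tame}
Ce^K\Big(\tau^{\frac12}+\norm{\one_{\{|D|\ge\Lambda/2\}}U_0}+C_\tau\Lambda^{-\frac1{6000}}\Big).
\end{equation}

Every other packet is invisible or belongs to $\mathcal W$. In both cases $\gamma(t)$ is at distance at least $2\rho$ from $\mathcal K_t$. For fixed $(\lambda,\omega,\pm)$, these packets contribute
\[
\chi(D)\Pi_\pm\Big(\sum\phi_\gamma^2\,\chi(D)\Pi_\pm U\Big).
\]
The function in parentheses has norm at most $M$ and vanishes within distance $\rho$ of $\mathcal K_t$. By \eqref{kernel}, the total contribution of these packets in $L^2(\mathcal K_t)$ is at most $C\sum_{\lambda\ge\Lambda}\rho^{-6}\lambda^{-1}\lesssim\Lambda^{-\frac12}$.

Since $e^K\tau^{\frac12}\to0$ as $\tau\to0$, we can fix $\tau$ so that \eqref{psi} holds and the first term in \eqref{tame} is at most $\kappa/4$. We then choose $\Lambda_0$ so that, for $\Lambda\ge\Lambda_0$, we have $\rho\le\tau^2/3$ and the remaining terms add up to at most $\kappa/4$. This gives \eqref{good}. \qed

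\section{Closing the estimates and proof of Theorem \ref{thm1}}\label{sec4}

\subsection{Approximation scheme and compactness}
For $n\ge1$, we set $v_n=J_{1/n}u_n$ and solve
\begin{equation}\label{approx}
\begin{cases}
\partial_tu_n-\nu\Delta u_n=PJ_{1/n}\big(j_n\times B_n-v_n\cdot\nabla v_n\big),\\
\partial_tE_n-\curl B_n=-j_n,\qquad\partial_tB_n+\curl E_n=0,\\
j_n=E_n+P(v_n\times B_n),
\end{cases}
\end{equation}
with data $(u_0,E_0,B_0)$. The operator $J_{1/n}$ maps $L^1$ to $L^2$ and $L^2$ to $W^{1,\infty}$, so the nonlinearity is locally Lipschitz on $L^2$. There is thus a unique local mild solution. It satisfies \eqref{energy} with equality, because
\[
\int(j_n\times B_n)\cdot v_n=-\int j_n\cdot P(v_n\times B_n),\qquad\int(v_n\cdot\nabla v_n)\cdot v_n=0.
\]
It is therefore global.

By uniqueness, the solution is axisymmetric. The special structure in Theorem \ref{thm1} is preserved for the same reason. Indeed, it amounts to invariance under
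\[
(u,E,B)(x)\mapsto(Su,SE,-SB)(Sx)
\]
for all reflections $S$ in planes containing the axis.

Since $L^1\subset H^{-2}$, the bound \eqref{M} holds on every interval $[0,T]$, uniformly in $n$. By the Aubin--Lions and Arzel\`a--Ascoli theorems, along a subsequence:
\begin{itemize}
\item $(u_n,E_n,B_n)\to(u,E,B)$ weakly in $L^2$, locally uniformly in time;
\item $(\nabla u_n,j_n)\to(\nabla u,j)$ weakly in $L^2_{t,x}$;
\item $u_n$ and $v_n$ converge to $u$ strongly in $L^2_{\loc}([0,\infty)\times\R^3)$.
\end{itemize}
In particular, $v_n\times B_n\to u\times B$ weakly in $L^2_tL^{3/2}$. The limit has the required symmetries, satisfies \eqref{energy}, and solves Maxwell's equations and Ohm's law. Every term of the momentum equation passes to the limit, except possibly the Lorentz force.

It remains to prove that, for each divergence-free $\Phi\in C_c^\infty([0,T)\times\R^3)$,
\begin{equation}\label{goal}
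\mathcal F_n(\Phi):=\int_0^T\!\!\int(j_n\times B_n)\cdot J_{1/n}\Phi\ \longrightarrow\ \mathcal F(\Phi):=\int_0^T\!\!\int(j\times B)\cdot\Phi.
\end{equation}
Averaging over rotations, we may assume that $\Phi$ is axisymmetric.

We have two bounds on $\mathcal F_n$, both uniform in $n$. The energy gives
\begin{equation}\label{F1}
|\mathcal F_n(\Xi)|\lesssim\norm\Xi_{L^\infty_{t,x}}.
\end{equation}
If $\Xi$ is divergence free and vanishes at $t=T$, then the first equation in \eqref{approx} gives
\begin{equation}\label{F2}
|\mathcal F_n(\Xi)|\lesssim\norm\Xi_*:=\norm\Xi_{L^\infty_tH^1}+\norm{\partial_t\Xi}_{L^\infty_tL^{3/2}}.
\end{equation}
Here we used that $u_n$ is bounded in $L^2_tH^1\subset L^1_tL^3$, and that $v_n\cdot\nabla v_n$ is bounded in $L^1_tL^{3/2}$.

\subsection{Removing the axis}
We write
\[
\Phi=\Phi_\theta e_\theta+\curl\Big(\frac\Psi re_\theta\Big)=\Phi_\theta e_\theta+\frac1r\big(-\partial_z\Psi\,e_r+\partial_r\Psi\,e_z\big),\qquad\Psi=\int_0^rs\,\Phi_z(t,s,z)\,ds.
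\]
The stream function $\Psi$ has compact support because $\div\Phi=0$. The quotient $a=\Psi/r^2=\int_0^1s\,\Phi_z(t,sx_h,x_3)\,ds$ is smooth in $(t,x)$.

Let $\eta$ be a smooth function equal to $1$ on $(-\infty,-2]$ and to $0$ on $[-1,\infty)$. Put $\eta_k(r)=\eta(\log r/\log k)$, and define $\Phi^k$ by multiplying both $\Phi_\theta$ and $\Psi$ by $1-\eta_k$. Then
\[
\Phi-\Phi^k=\eta_k\Phi+r\eta_k'\,a\,e_z,\qquad|r\eta_k'|+|r^2\eta_k''|\lesssim\frac{\one_{[k^{-2},k^{-1}]}(r)}{\log k}.
\]
It follows that $\norm{\Phi-\Phi^k}_*\to0$, and that $\Phi-\Phi^k\to0$ boundedly and almost everywhere.

By \eqref{F2} and dominated convergence, it suffices to prove \eqref{goal} for each $\Phi^k$. We may thus assume that $\Phi_\theta$ and $\Psi$ are supported in $\{|x|\le R-1,\ r\ge2r_0\}$, for some $R\ge1$ and $r_0\in(0,1)$.

\subsection{Convergence of the Lorentz force}
Fix $\kappa\in(0,1)$. Take $\Lambda\ge\Lambda_0$ so large that $\norm{(\mathrm{Id}-S_\Lambda)B}_{L^2(0,T;L^2)}\le\kappa$. For large $n$, Proposition \ref{prop:main} applies with $\delta=1/n$ and provides a function $\psi=\psi_n$. We also regard $\psi$ as a function of $(t,x)$, through $y=\bar x$. The constants below depend on $\Phi$, but not on $n$, $\kappa$ or $\Lambda$.

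\emph{The force on the exceptional rays.}
The field $\psi\Phi$ is not divergence free, so we correct it. In the plane $y=(r,z)$, let $\Theta=\frac1{2\pi}\log|\cdot|*\psi$, so that $\Delta\Theta=\psi$. We also have $\Theta=\frac1{8\pi}|y|^2(\log|y|-1)*\Delta\psi$. Taking the trace-free part of the Hessian gives
\[
2\nabla^2\Theta-\psi\,\mathrm{Id}=\frac1{4\pi}\Big(2\frac{y\otimes y}{|y|^2}-\mathrm{Id}\Big)*\Delta\psi.
\]
The kernel on the right is bounded. Hence \eqref{psi} and the bound on the support of $\psi$ give
\begin{equation}\label{Theta1}
\norm{2\nabla^2\Theta-\psi\,\mathrm{Id}}_{L^\infty}+\norm{\nabla\Theta}_{L^\infty}\lesssim\kappa.
\end{equation}
Next, $\norm{\nabla\psi}_{L^2}^2=-\int\psi\Delta\psi\le\kappa$. By the Calder\'on--Zygmund and Hardy--Littlewood--Sobolev inequalities, uniformly in time,
\begin{equation}\label{Theta2}
\norm{\nabla^2\Theta}_{H^1}\lesssim\kappa^{\frac12},\qquad\norm{\partial_t\nabla^2\Theta}_{L^{3/2}}+\norm{\partial_t\nabla\Theta}_{L^6}\lesssim\kappa.
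\end{equation}

Now define
\[
\widetilde\Psi=2\nabla\Theta\cdot\nabla\Psi,\qquad\Xi=\psi\Phi_\theta e_\theta+\curl\Big(\frac{\widetilde\Psi}re_\theta\Big).
\]
The field $\Xi$ is divergence free, vanishes at $t=T$, and is supported in $\mathcal K$. Since
\[
\nabla\widetilde\Psi-\psi\nabla\Psi=(2\nabla^2\Theta-\psi\,\mathrm{Id})\nabla\Psi+2\nabla^2\Psi\,\nabla\Theta,
\]
the bounds \eqref{Theta1} and \eqref{Theta2} yield $\norm{\Xi-\psi\Phi}_{L^\infty_{t,x}}\lesssim\kappa$ and $\norm\Xi_*\lesssim\kappa^{\frac12}$. By \eqref{F1} and \eqref{F2}, we conclude that
\begin{equation}\label{wild}
|\mathcal F_n(\psi\Phi)|\lesssim\kappa^{\frac12}.
\end{equation}

\emph{The force elsewhere.}
For large $n$, the bounded field $J_{1/n}((1-\psi)\Phi)(t)$ vanishes outside $\mathcal K_t$. By \eqref{good}, we may replace $B_n$ by $S_\Lambda B_n$ in $\mathcal F_n((1-\psi)\Phi)$, with an error $O(\kappa)$. Moreover, $S_\Lambda B_n\to S_\Lambda B$ in $L^2([0,T]\times\mathcal K)$, since $B_n(t)\to B(t)$ weakly and $S_\Lambda$ has a Schwartz kernel. By the choice of $\Lambda$, it follows that
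\[
\mathcal F_n((1-\psi)\Phi)=\int_0^T\!\!\int(j_n\times B)\cdot J_{1/n}\Phi-\int_0^T\!\!\int(j_n\times B)\cdot J_{1/n}(\psi\Phi)+O(\kappa)+o(1)
\]
as $n\to\infty$.

The first integral tends to $\mathcal F(\Phi)$. In the second one, $J_{1/n}(\psi\Phi)$ is bounded, and is $O(\kappa)$ in $L^2_{t,x}$. We split it according to whether $|B|\le\kappa^{-\frac12}$ or not. Adding \eqref{wild}, we arrive at
\[
\limsup_{n\to\infty}|\mathcal F_n(\Phi)-\mathcal F(\Phi)|\lesssim\kappa^{\frac12}+\norm{B\one_{\{|B|>\kappa^{-1/2}\}}}_{L^2(0,T;L^2)}.
\]
Letting $\kappa\to0$ proves \eqref{goal}, and with it Theorem \ref{thm1}. \qed

\section{Large speeds of light and proof of Theorem \ref{thm2}}\label{sec5}

We return to the original variables. Constants may now depend on $\nu$, $\sigma$ and $\mathcal D$. They never depend on $c$, and depend on $N$ only when indicated.

\subsection{Linear estimates}
For a time interval $I$ starting at $t_0$, set
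\[
\norm w_{X(I)}=\norm w_{L^\infty(I;\dot H^{\frac12})}+\norm w_{L^2(I;\dot H^{\frac32}\cap L^\infty)}.
\]
This norm controls that of $L^4(I;\dot H^1)$. We use the classical product laws \cite[Chapter 2]{BCD}
\begin{equation}\label{prod}
\norm{fg}_{\dot B^{s+s'-\frac32}_{2,1}}\lesssim\norm f_{\dot H^s}\norm g_{\dot H^{s'}},\qquad\norm{fg}_{\dot H^s}\lesssim\norm f_{\dot H^{\frac32}\cap L^\infty}\norm g_{\dot H^s},
\end{equation}
where $s,s'\in(-\frac32,\frac32)$, with $s+s'>0$ in the first one.

If $\partial_tw-\nu\Delta w=f_1+f_2$ on $I$, then
\begin{equation}\label{heat}
\norm w_{X(I)}\lesssim\norm{w(t_0)}_{\dot H^{\frac12}}+\norm{f_1}_{L^2(I;\dot B^{-\frac12}_{2,1})}+\norm{f_2}_{L^1(I;\dot H^{\frac12})}.
\end{equation}
Only the $L^2_tL^\infty$ bound goes beyond the energy estimate. For the data and for $f_2$, it follows from $\dot H^{\frac12}\subset\dot B^{-1}_{\infty,2}$ and the heat characterization of that space \cite[Theorem 2.34]{BCD}. The bound for $f_1$ is the maximal estimate of \cite{AG}. To see it directly, note that the contribution of $f_1$ to $\norm{w(t)}_{L^\infty}$ is at most
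\[
C\sum_k\int_{t_0}^t4^ke^{-4^k(t-s)/C}\,2^{-\frac k2}\norm{\Delta_kf_1(s)}\,ds.
\]
Pairing this with $g\in L^2(I)$ gives at most $C\int_I\norm{f_1}_{\dot B^{-1/2}_{2,1}}g^*\,ds$, where $g^*$ is the Hardy--Littlewood maximal function of $g$.

Next, consider the Maxwell system
\begin{equation}\label{linmax}
\partial_tE-c\curl B+cj=cg_1,\qquad\partial_tB+c\curl E=g_2,\qquad j=\sigma(cE+g_0).
\end{equation}
In any space $\dot H^s$, we have the identity
\[
\frac12\frac d{dt}\norm{(E,B)}_{\dot H^s}^2+\sigma\norm{cE}_{\dot H^s}^2=\langle g_1-\sigma g_0,cE\rangle_{\dot H^s}+\langle g_2,B\rangle_{\dot H^s}.
\]
Hence, uniformly in $c$ and $I$,
\begin{equation}\label{max}
\norm{(E,B)}_{L^\infty_t\dot H^s}+\norm{(j,cE)}_{L^2_t\dot H^s}\lesssim\norm{(E,B)(t_0)}_{\dot H^s}+\norm{(g_0,g_1)}_{L^2_t\dot H^s}+\norm{g_2}_{L^1_t\dot H^s}.
\end{equation}

\subsection{The limiting system}

\begin{lem}\label{lem:MHD}
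For every datum in $\mathcal D$ and every $N\ge1$, system \eqref{MHD} with data $(u_0^N,B_0^N)$ has a global smooth solution $Y=(v,b)$. For all integers $k\ge0$, it satisfies
\[
\norm Y_{X(\R^+)}\lesssim1,\qquad\norm Y_{L^\infty(\R^+;H^k)}+\norm{\nabla Y}_{L^2(\R^+;H^k)}\lesssim_{k,N}1.
\]
\end{lem}

\begin{proof}
The local smooth solution keeps the symmetries of its data and satisfies the energy identity. The nonlinear terms are first derivatives of quadratic expressions in $Y$, so
\begin{equation}\label{Hk}
\frac d{dt}\norm Y_{H^k}^2+\min(\nu,\sigma^{-1})\norm{\nabla Y}_{H^k}^2\lesssim_k\norm Y_{L^\infty}^2\norm Y_{H^k}^2.
\end{equation}
It is therefore enough to bound $\norm Y_X$ on the interval of existence.

Let $Y^{\rm lin}$ solve the linear heat equations with the same data. For any $L\ge1$,
\[
\norm{Y^{\rm lin}}_{L^4(0,T_0;\dot H^1)}\lesssim\eps_L+(L^2T_0)^{\frac14}.
\]
By \eqref{tight}, this is as small as we wish for some $T_0>0$ depending only on $\mathcal D$. Moreover, \eqref{prod} and \eqref{heat} give $\norm{Y-Y^{\rm lin}}_X\lesssim\norm Y_{L^4_t\dot H^1}^2$. A continuity argument then yields $\norm Y_{X(0,T_0)}\lesssim1$.

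By the energy identity, $\norm{Y(t_1)}_{H^1}\lesssim1$ for some $t_1\le T_0/2$. By \eqref{Hk} with $k=1$, we get $\norm{Y(t_2)}_{H^2}\lesssim1$ for some $t_2\in[t_1,T_0]$.

For $t\ge t_2$, we argue as in \cite{Le}. The functions $\Gamma=b\cdot e_\theta/r$ and $\Omega=\curl v\cdot e_\theta/r$ solve
\[
\partial_t\Gamma+v\cdot\nabla\Gamma=\frac1\sigma\Big(\Delta+\frac2r\partial_r\Big)\Gamma,\qquad\partial_t\Omega+v\cdot\nabla\Omega=\nu\Big(\Delta+\frac2r\partial_r\Big)\Omega-\partial_z\Gamma^2.
\]
Pointwise, $|\Gamma|\le|\nabla b|$ and $|\Omega|\le|\nabla\curl v|$. Thus $\Gamma(t_2)$ is bounded in $L^2\cap L^3$, and $\Omega(t_2)$ in $L^2$. The operator $r^{-1}\partial_r$ contributes with the favorable sign to $L^p$ estimates. Hence, on $\{t\ge t_2\}$,
\[
\norm\Gamma_{L^\infty_t(L^2\cap L^3)}+\norm{\nabla\Gamma}_{L^2_tL^2}\lesssim1,\qquad\norm\Omega_{L^\infty_tL^2}\lesssim1+\norm\Gamma_{L^\infty_tL^3}\norm\Gamma_{L^2_tL^6}\lesssim1.
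\]

The vorticity equation is
\[
(\partial_t+v\cdot\nabla-\nu\Delta)\curl v=v_r\Omega\,e_\theta-\partial_z(\Gamma b).
\]
We test it with $\curl v$ and use
\[
\norm v_{L^6}\norm\Omega\,\norm{\curl v}_{L^3}\lesssim\norm\Omega\,\norm{\nabla v}^{\frac32}\norm{\nabla^2v}^{\frac12}.
\]
This gives
\[
\frac d{dt}\norm{\nabla v}^2+\nu\norm{\nabla^2v}^2\lesssim\norm\Omega^{\frac43}\norm{\nabla v}^2+\norm\Gamma_{L^3}^2\norm{\nabla b}^2.
\]
The right-hand side is integrable in time by the energy identity. So $v$ is bounded in $L^\infty_tH^1\cap L^2_t(\dot H^1\cap\dot H^2)$, and hence in $X$.

Finally, the $\dot H^{\frac12}$ energy estimate for $b$, the second law in \eqref{prod} and Gr\"onwall's lemma bound $b$ in $L^\infty_t\dot H^{\frac12}\cap L^2_t\dot H^{\frac32}$. The first law in \eqref{prod} and \eqref{heat} then bound $b$ in $X$.
\end{proof}

\subsection{Existence of global solutions}
Let $(v,b)$ be given by Lemma \ref{lem:MHD}. We build an approximate solution with an initial layer by setting
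\[
F=\frac1\sigma\curl b-P(v\times b),\qquad\mathcal E=e^{-\sigma c^2t}E_0^N,\qquad E^a=\frac Fc+\mathcal E,\qquad j^a=\curl b+\sigma c\,\mathcal E.
\]
Then $j^a=\sigma(cE^a+P(v\times b))$ and $\partial_tb+\curl F=0$. Moreover, $\norm{j^a}_{L^2(\R^+;\dot H^{1/2})}\lesssim1$, uniformly in $c$ and $N$.

We look for a solution of the form $(u,E,B,j)=(v,E^a,b,j^a)+(w,E',B',j')$. System \eqref{NSM} becomes $\partial_tw-\nu\Delta w=P(f_1+f_2)$, coupled with \eqref{linmax} for $(E',B',j')$, where
\begin{align*}
f_1&=j^a\times B'+j'\times(b+B')-\div(v\otimes w+w\otimes v+w\otimes w),\\
g_0&=P\big(v\times B'+w\times(b+B')\big),\\
f_2&=\sigma c\,\mathcal E\times b,\qquad g_1=-c^{-2}\partial_tF,\qquad g_2=-c\curl\mathcal E.
\end{align*}
By Lemma \ref{lem:MHD}, $F$ is bounded in $L^\infty_tH^1$ and $\partial_tF$ in $L^2_tH^1$, by constants depending on $N$. Therefore, for $c\ge1$,
\begin{equation}\label{errors}
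\norm{(w,E',B')(0)}_{\dot H^{\frac12}}+\norm{g_1}_{L^2_t\dot H^{\frac12}}+\norm{(f_2,g_2)}_{L^1_t\dot H^{\frac12}}\lesssim\vartheta:=\eps_N+\frac{C_N}c.
\end{equation}

Given $\eta>0$, we split $\R^+$ into consecutive intervals $I$ on each of which
\[
\norm v_{L^2(I;\dot H^{\frac32}\cap L^\infty)}+\norm{(v,b)}_{L^4(I;\dot H^1)}+\norm{j^a}_{L^2(I;\dot H^{\frac12})}\le\eta.
\]
Their number can be bounded in terms of $\eta$ and $\mathcal D$, independently of $c$ and $N$.

Consider one such interval, starting at $t_0$, and set $\vartheta_I=\vartheta+\norm{(w,E',B')(t_0)}_{\dot H^{1/2}}$. Take a pair $(w,B')$ of size
\[
\mathcal Z=\norm w_{X(I)}+\norm{B'}_{L^\infty(I;\dot H^{\frac12})}\le1.
\]
We first compute $g_0$ and solve \eqref{linmax}. We then insert the resulting current $j'$ in $f_1$ and solve the heat equation. By \eqref{prod},
\[
\norm{g_0}_{L^2(I;\dot H^{\frac12})}\lesssim(\eta+\mathcal Z)\mathcal Z,\qquad\norm{f_1}_{L^2(I;\dot B^{-\frac12}_{2,1})}\lesssim(\eta+\mathcal Z)\mathcal Z+\norm{j'}_{L^2(I;\dot H^{\frac12})}.
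\]
The last term has no small factor, but \eqref{max} bounds it by $C(\vartheta_I+(\eta+\mathcal Z)\mathcal Z)$. By \eqref{heat} and \eqref{max}, the new pair thus has size at most
\[
C_1\big(\vartheta_I+(\eta+\mathcal Z)\mathcal Z\big).
\]
The same estimates show that this map has Lipschitz constant $O(\eta+\vartheta_I)$ on the ball $\{\mathcal Z\le2C_1\vartheta_I\}$.

We now fix $\eta$ small. Whenever $\vartheta_I$ is small enough, the map is a contraction of this ball. Its fixed point is continuous in time with values in $\dot H^{\frac12}$, and all of its norms in \eqref{heat} and \eqref{max}, with $s=\frac12$, are $O(\vartheta_I)$. Iterating over the boundedly many intervals, we find $\vartheta_0>0$ such that, if $\vartheta\le\vartheta_0$, there is a global solution with
\begin{equation}\label{close}
\norm w_{X(\R^+)}+\norm{(E',B')}_{L^\infty(\R^+;\dot H^{\frac12})}+\norm{j'}_{L^2(\R^+;\dot H^{\frac12})}\lesssim\eps_N+\frac{C_N}c.
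\end{equation}
Fix $N$ with $\eps_N\le\vartheta_0/2$, and set $c_0=1+2C_N/\vartheta_0$. For $c>c_0$, this gives a global solution satisfying the homogeneous bounds in \eqref{uniform}. The bound on $cE=j/\sigma-P(u\times B)$ follows from \eqref{prod}.

It remains to check that the energy is finite. Since $u\in L^4_tL^6\cap L^\infty_tL^3$ and $B\in L^\infty_tL^3$, the products $u\times B$ and $u\otimes u$ belong to $L^2_{\loc}(\R^+;L^2)$. The linear Maxwell system then gives $(E,B)\in C_tL^2$ and $j\in L^2_{\loc}(\R^+;L^2)$. Hence $j\times B\in L^2_{\loc}(\R^+;L^{6/5})$, and the heat equation gives $u\in C_tL^2\cap L^2_{\loc}(\R^+;\dot H^1)$. These bounds justify the energy computation. Thus \eqref{energy} holds with equality, and \eqref{uniform} follows.

\subsection{Uniqueness, regularity and convergence}
We use the weak--strong uniqueness principle of \cite[Proposition 5.1]{AHH}. It states that two weak solutions of \eqref{NSM} with the same data, both satisfying \eqref{energy}, coincide as soon as one of them has
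\[
u\in L^2_{\loc}(\R^+;L^\infty),\qquad E\in L^2_{\loc}(\R^+;L^3),\qquad B\in L^\infty_{\loc}(\R^+;L^3).
\]
Our solution has these properties by \eqref{uniform}, so it is the only weak solution.

Now let $s\in(\frac12,\frac32)$, and regard $u$ as a given coefficient. By \eqref{prod} and \eqref{max}, the Maxwell--Ohm system is linear and well posed both in $\dot H^{\frac12}$ and in $\dot H^{\frac12}\cap\dot H^s$, with
\[
\norm{(E,B)}_{L^\infty_t\dot H^s}+\norm j_{L^2_t\dot H^s}\lesssim_s e^{C_s\norm u_X^2}\norm{(E_0,B_0)}_{\dot H^s}.
\]
Then $j\times B$ is bounded in $L^2_t\dot H^{s-1}$, by \eqref{prod}. The same argument applies to the linear equation
\[
\partial_tw-\nu\Delta w=P\big(j\times B-u\cdot\nabla w\big),
\]
which is solved by $w=u$. It bounds $u$ in $L^\infty_t\dot H^s\cap L^2_t\dot H^{s+1}$.

Finally, denote by $Y_N$ the solution given by Lemma \ref{lem:MHD}. By uniqueness, \eqref{close} holds for the same $(u,B)$ and every large $N$, provided $c$ is large in terms of $N$. Comparing two values of $N$ and letting $c\to\infty$ gives
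\[
\norm{Y_N-Y_{N'}}_{L^\infty_t\dot H^{\frac12}}\lesssim\eps_N+\eps_{N'}.
\]
Thus $Y_N$ converges to some $Y\in X(\R^+)$ which solves \eqref{MHD} with data $(u_0,B_0)$. This is the only solution in $L^4_t\dot H^1$, by \eqref{prod} and \eqref{heat} on short intervals. Using \eqref{close} once more, we get
\[
\limsup_{c\to\infty}\ \sup_{\mathcal D}\norm{(u,B)-Y}_{L^\infty(\R^+;\dot H^{\frac12})}\lesssim\eps_N.
\]
Letting $N\to\infty$ completes the proof of Theorem \ref{thm2}. \qed

\end{document}
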